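\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}

\newtheorem{theostar}{Theorem}
\renewcommand*{\thetheostar}{\Alph{theostar}}
\newtheorem*{conjstar}{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\title{On the Frey--Mazur conjecture over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Frey--Mazur conjecture for every global field of positive characteristic. If $K$ is a function field of genus $g$ over $\FF_q$ and $\ell>c(q)(g+1)$ is a prime, then two elliptic curves over $K$ with isomorphic $\ell$-torsion are isogenous over $K$. There is no hypothesis on the reduction of the curves or on the characteristic. We also obtain a uniform surjectivity theorem for products of elliptic curves. The proof studies the thin part of a sequence of modular surfaces by means of intersection theory and approximate groups.
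\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field with separable closure $K^s$, and let $E$ be an elliptic curve over $K$. For a prime $\ell$ different from the characteristic, the torsion subgroup $E[\ell]$ is a plane over $\FF_\ell$ on which $\Gal(K^s/K)$ acts. An isogeny of degree prime to $\ell$ induces an isomorphism between these representations. This paper is about the converse, for $\ell$ large in terms of $K$ alone.

\subsection{Congruences between elliptic curves}

\subsubsection{The conjecture}

The following statement originates, for number fields, in Mazur's paper \cite{Mazur}.

\begin{conjstar}[Frey--Mazur]
For every global field $K$ there is an $N(K)$ such that, if $\ell>N(K)$ is a prime and $E_1,E_2$ are elliptic curves over $K$ with $E_1[\ell]\cong E_2[\ell]$, then $E_1$ and $E_2$ are isogenous.
\end{conjstar}

For a given pair of curves this follows from the isogeny theorem. The difficulty is that both curves vary, with no bound on their conductors.

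\subsubsection{Earlier results over function fields}

For a single non-isotrivial elliptic curve, the uniform surjectivity of the geometric Galois representation is due to Cojocaru and Hall \cite{CH}; see also Poonen \cite{Poonen}. This is a statement about modular curves, whereas pairs of elliptic curves lead to surfaces.

Bakker and Tsimerman \cite{BT} proved the analogue of the conjecture for non-isotrivial curves over function fields of complex curves, with a bound depending only on the gonality. Their proof rests on volume estimates in products of hyperbolic planes and, as they point out, applies only in characteristic zero. Recently Sajadi \cite{Sajadi} proved a theorem of Frey--Mazur type in every characteristic for non-isotrivial \emph{semistable} curves. A base change does not reduce the conjecture for $K$ to the semistable case over a fixed field: the extension over which $E$ becomes semistable depends on $E$, and its genus is unbounded.

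\subsection{Results}

We fix a power $q$ of a prime $p$ and put $k=\overline\FF_q$. By a function field over $\FF_q$ we mean that of a smooth, projective, geometrically connected curve. Our main result settles the conjecture in positive characteristic.

\begin{theostar}\label{Main1}
There is a constant $c(q)$ with the following property. Let $K$ be a function field of genus $g$ over $\FF_q$ and let $\ell>c(q)(g+1)$ be a prime. If $E_1,E_2$ are elliptic curves over $K$ and the Galois modules $E_1[\ell]$, $E_2[\ell]$ are isomorphic, then $E_1$ and $E_2$ are isogenous over $K$.
\end{theostar}

The same proof determines the geometric Galois group of the $\ell$-torsion of any product of non-isotrivial, pairwise non-isogenous curves.

\begin{theostar}\label{Main2}
Let $K$ and $\ell$ be as in Theorem \ref{Main1}. Let $E_1,\dots,E_r$ be non-isotrivial elliptic curves over $K$, no two of which are isogenous over $\overline K$. Then $\Gal(K^s/kK)$ acts on $E_1[\ell]\times\dots\times E_r[\ell]$ through the whole of $\SL_2(\FF_\ell)^r$.
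\end{theostar}

The linear dependence on $g$ is optimal in Theorem \ref{Main2}, since $X_0(\ell)$ has genus at most $(\ell+1)/12$. We do not obtain an explicit value for $c(q)$. We also do not treat infinite constant fields or composite levels, both of which are allowed in \cite{Sajadi}, and our bound involves the genus rather than the gonality.

\subsection{Thin parts}

\subsubsection{An analogy}

Raimbault \cite{Raimbault} showed that the thin part is negligible in various sequences of congruence orbifolds, among them certain Hilbert modular surfaces. Three ideas in his paper resemble steps of our proof.
\begin{itemize}
\item Short elements fall into finitely many types \cite[Section 3]{Raimbault}.
\item Each of them has few fixed points in a congruence quotient \cite[Section 6]{Raimbault}.
\item A compactness argument can finish the proof: if short loops persist along a sequence, they generate a group which is too degenerate to exist \cite[Section 3]{Raimbault}.
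\end{itemize}
There is, however, no symmetric space in our setting.

Let $G=\PSL_2(\FF_\ell)$. A congruence between two elliptic curves gives a curve on one of the surfaces $(X(\ell)\times X(\ell))/G$ studied by Kani and Schanz \cite{KS}. Over $\CC$ these are congruence quotients of $\HH^2\times\HH^2$ with volume of order $\ell^3$. In any characteristic the role of the thin part is played by the $O(\ell)$ points with non-trivial stabiliser. As in \cite{BT}, the Riemann--Hurwitz formula forces a curve of small genus and degree $d$ to pass through these points with total multiplicity $\gg d$. We have to show that it cannot.

\subsubsection{Sketch of the proof}

We view the curve as a correspondence on $X(\ell)$. Counts of ramification types and of fixed points, combined with the Hodge index theorem, give $d\ll\ell$. If the elliptic curves are not isogenous, the Riemann hypothesis over $\FF_q$ gives $d\gg\ell$, by an argument which goes back to Serre \cite{Serre_Cheb}.

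These bounds are compatible, but they determine the order of $d$. The Hodge index theorem, applied to the square of the correspondence, then shows that its \emph{generic} orbit has $\gg d^3$ closed paths of length four through each point. This is the largest possible order. The structure theory of approximate groups, whose role resembles that of the Borel density theorem in \cite{Raimbault}, now produces a curve with a faithful action of $G$ and genus $o(|G|)$. This contradicts a bound of Hurwitz type.

Playing a count of closed paths against an eigenvalue of high multiplicity is an idea of Sarnak and Xue \cite{SX}. Its combination with the Balog--Szemer\'edi--Gowers theorem comes from Bourgain and Gamburd \cite{BG}.

\subsection{Outline}

Section \ref{prelim} collects what we need about modular curves and correspondences. In Section \ref{sequence} we attach a correspondence to a congruence and bound its degree from below. The thin part is studied in Section \ref{thin} and the compactness argument occupies Section \ref{limit}. Theorems \ref{Main1} and \ref{Main2} are deduced in Section \ref{last}.

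\section{Modular curves and correspondences}\label{prelim}

Throughout, $\ell\ge 61$ is a prime different from $p$ and $G=\PSL_2(\FF_\ell)$, so that $|G|=\ell(\ell^2-1)/2$. We use the following classical facts (see \cite[II.8]{Huppert}).
\begin{itemize}
\item $G$ is simple and $\Aut(G)=\PGL_2(\FF_\ell)$.
\item The centraliser in $G$ of a non-trivial element has order at most $\ell+1$.
\item A maximal subgroup is a Borel subgroup or has order at most $\ell+1$.
\item The $p$-subgroups are cyclic or dihedral, and the normaliser of a cyclic $p$-subgroup of order at least $3$ is dihedral.
\end{itemize}

A \emph{$G$-curve} is a smooth, projective, connected curve over $k$ with a faithful action of $G$. If $\sigma\ne1$ belongs to the stabiliser $G_x$ of a point, we put $i_x(\sigma)=v_x(\sigma\pi-\pi)$, where $\pi$ is a uniformiser at $x$. This is the minimum of $v_x(\sigma f-f)$ over the local ring, and the exponent of the different at $x$ is $\sum_{\sigma\in G_x-\{1\}}i_x(\sigma)$ \cite[Chapter IV]{Serre_local}.

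\subsection{Fixed points on $X(\ell)$}

Let $\sE$ be the elliptic curve
$$
y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac1{j-1728}
$$
over $\FF_p(j)$. It has invariant $j$ and good reduction outside $\{0,1728,\infty\}$. By Igusa's theorem \cite{Igusa} (see also \cite{KM}), the projective representation on $\sE[\ell]$ defines a Galois cover $X=X(\ell)$ of the $j$-line over $k$, with group $G$, and
\begin{equation}\label{genus}
2g_X-2=|G|\left(\frac16-\frac1\ell\right)\ge\frac{|G|}7.
\end{equation}
It is unramified outside $\{0,1728,\infty\}$. The points above $\infty$, called cusps, have stabilisers of order $\ell$. All other stabilisers have order at most $12$. We denote by $R$ the set of points with non-trivial stabiliser.

\begin{lem}\label{fix}
\begin{enumerate}
\item We have $\sum_{x\in R}|G_x|\le3|G|$. Each $\sigma\ne1$ has at most $3(\ell+1)$ fixed points, and $i_x(\sigma)\le36$ at each of them.
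\item A cusp $x$ is determined by $G_x$ and by the character $\chi_x$ through which $G_x$ acts on the cotangent line at $x$.
\item If $H$ is a proper subgroup of $G$, the genus of $X/H$ is at least $\ell/14-O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $R$ consists of at most three orbits, and in each of them the number of fixed points of $\sigma$ is at most the order of its centraliser. At a cusp $i_x(\sigma)=1$. Any other orbit has at least $|G|/12$ points, while the different has degree $2g_X-2+2|G|\le3|G|$. This gives (1).

The cusps with a given stabiliser $I$ are permuted simply transitively by $N_G(I)/I$. This group acts freely on the non-trivial characters of $I$, whence (2).

For (3) we may take $H$ maximal. Let $n_H$ be the number of its non-trivial elements which have a fixed point. By (1) and Riemann--Hurwitz,
$$
|H|\,(2g_{X/H}-2)\ge |G|/7-108(\ell+1)n_H .
$$
A Borel subgroup has index $\ell+1$ and contains $O(\ell)$ elements whose order is $\ell$ or at most $12$, so in this case $2g_{X/H}-2\ge(\ell+1)/7-O(1)$. Otherwise $n_H\le|H|\le\ell+1$ and $2g_{X/H}-2\ge\ell(\ell-1)/14-108(\ell+1)$.
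\end{proof}

Let $E$ be a non-isotrivial elliptic curve over a function field $K$ of genus $g$ over $\FF_q$. Write $j(E)=t^{p^n}$ with $t\in K-K^p$, so that $K/\FF_q(t)$ is separable. We call $t$ the \emph{separable invariant} of $E$. The curve $E$ is a quadratic twist of the $n$-th Frobenius transform of $\sE_t$. Hence $E$ and $\sE_t$ are isogenous over $\overline K$, and they have the same projective representation modulo $\ell$. We recover the following result of \cite{CH}.

\begin{lem}\label{single}
If $\ell/(g+1)$ is larger than an absolute constant, the image of $\Gal(K^s/kK)$ on $E[\ell]$ is $\SL_2(\FF_\ell)$.
\end{lem}

\begin{proof}
If $H\subset G$ is the projective image, then $k(X/H)$ embeds in $kK$. So $H=G$ by Lemma \ref{fix}(3). The lemma follows because $\SL_2(\FF_\ell)$ is perfect.
\end{proof}

\subsection{A Hurwitz bound}

Hurwitz's bound fails for general groups in characteristic $p$. For $G$ it remains true up to a constant, even when $p$ divides $|G|$.

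\begin{lem}\label{hurwitz}
There is a $c_p>0$, independent of $\ell$, such that every $G$-curve has genus at least $c_p|G|$.
\end{lem}

\begin{proof}
Let $Y$ be a $G$-curve of genus $h$. The group $G$ is not solvable. It does not embed in $\PGL_2(k)$ either, since there the normaliser of a subgroup of order $\ell$ acts on it through $\pm1$. So $h\ge2$. Let $h_0$ be the genus of $Y/G$. Then
\begin{equation}\label{RH}
0<\frac{2h-2}{|G|}=2h_0-2+\sum_b\left(1-\frac1{e_b}+s_b\right),
\end{equation}
where $b$ runs over the branch points. Here $e_b$ is the order of an inertia group $P\rtimes T$ above $b$, with $P$ its wild part, and
$$
s_b=\frac1{e_b}\sum_{\tau\in P-\{1\}}\operatorname{dp}(\tau),\qquad \operatorname{dp}(\tau)=i(\tau)-1\ge1 .
$$

We claim that $s_b$ can take only finitely many values in a bounded interval, independently of $\ell$ and $Y$. We use two facts. First, if a subgroup of $T$ centralises $\tau$ then its order divides $\operatorname{dp}(\tau)$ \cite[IV, Proposition 9]{Serre_local}. Second, $\operatorname{dp}(\tau^p)\ge p\operatorname{dp}(\tau)$, because $\tau^p-1=(\tau-1)^p$ on the local ring and $\tau-1$ raises valuations by at least $\operatorname{dp}(\tau)$.

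If $|P|>4$, then $P$ has a characteristic cyclic subgroup $\langle\tau\rangle$ of index at most $2$ and of order $p^a\ge3$. Its normaliser in $G$ is dihedral, so a subgroup of index at most $2$ in $T$ centralises $\tau$. Therefore
$$
e_bs_b\ge\sum_{n=0}^{a-1}(p^{a-n}-p^{a-n-1})\,p^n\,\frac{|T|}2\ge\frac{a\,e_b}8 .
$$
Thus a bound on $s_b$ gives a bound on $|P|$. The centraliser $T_0$ of $P$ in $T$ then has bounded index, and $|P|\,[T:T_0]\,s_b$ is an integer by the first fact. This proves the claim.

Suppose now that \eqref{RH} tends to $0$ along some sequence. Each branch point contributes at least $1/2$, so $h_0$, the number of branch points and the $s_b$ are bounded. Along a subsequence they are constant and each $e_b$ is non-decreasing. Then \eqref{RH} is positive and non-decreasing, a contradiction.
\end{proof}

\subsection{Correspondences}

Let $Y_1,Y_2$ be smooth, projective, connected curves over $k$, of genera $h_1,h_2\ge1$. By a \emph{correspondence} we mean an effective divisor $S$ on $Y_1\times Y_2$ whose components are finite and separable over both factors. We write $d_i(S)$ for its degree over $Y_i$ and $m_S(x,y)$ for its multiplicity at $(x,y)$.

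\subsubsection{The Castelnuovo--Severi form}

By the Hodge index theorem the bilinear form
$$
\langle S,S'\rangle=d_1(S)d_2(S')+d_2(S)d_1(S')-S\cdot S'
$$
is positive semi-definite. If $Y_1=Y_2$, the diagonal satisfies $\langle\Delta,\Delta\rangle=2h_1$. For an irreducible $S$ the adjunction formula reads
\begin{equation}\label{adj}
2p_a(S)-2=S^2+(2h_1-2)d_1(S)+(2h_2-2)d_2(S).
\end{equation}
The left-hand side is at least $(2h_2-2)d_2(S)$ by Riemann--Hurwitz, so that
\begin{equation}\label{norm}
\langle S,S\rangle\le2d_1(S)d_2(S)+2h_1d_1(S)\qquad(S\text{ irreducible}).
\end{equation}

\subsubsection{Composition}

Let $\Gamma$ be an irreducible correspondence with normalisation $Z$. For $z\in Z$ let $e_i(z)$ be the ramification index over $Y_i$, and let $m(z)=\min(e_1(z),e_2(z))$. Then $m_\Gamma(x,y)$ is the sum of the $m(z)$ over the points $z$ above $(x,y)$.

We denote by $\Gamma^t\Gamma$ the push-forward of the cycle $Z\times_{Y_2}Z$ to $Y_1\times Y_1$. It is a symmetric correspondence of degree $d_1(\Gamma)d_2(\Gamma)$ over each factor. The projection formula gives
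\begin{equation}\label{trace}
\langle\Gamma^t\Gamma,\Delta\rangle=\langle\Gamma,\Gamma\rangle .
\end{equation}

\begin{lem}\label{compose}
We have $m_{\Gamma^t\Gamma}(x,x')\ge\sum_ym_\Gamma(x,y)\,m_\Gamma(x',y)$.
\end{lem}

\begin{proof}
Let $z,z'$ lie above $(x,y)$ and $(x',y)$, with ramification indices $(e_1,e_2)$ and $(e_1',e_2')$. Let $u_b,u_b'$ be the ramification indices over the two copies of $Z$ of a branch $b$ of $Z\times_{Y_2}Z$ at $(z,z')$. Then $u_be_2=u_b'e_2'$, $\sum_bu_b=e_2'$ and $\sum_bu_b'=e_2$. The contribution of these branches to the multiplicity is thus
$$
\sum_b\min(u_be_1,u_b'e_1')=\min(e_1e_2',e_2e_1')\ge m(z)m(z').
$$
It remains to sum over $y$, $z$ and $z'$.
\end{proof}

\subsubsection{Multiplicities on the thin part}

\begin{lem}\label{hodge}
Let $S=\sum_\alpha w_\alpha S_\alpha$ be a correspondence on $X\times X$, the $S_\alpha$ being irreducible and distinct. Then
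$$
\sum_{x\in R,\ y\in X}m_S(x,y)^2\le2d_1(S)d_2(S)+4|G|\sum_\alpha w_\alpha^2\bigl(d_1(S_\alpha)+d_2(S_\alpha)\bigr).
$$
\end{lem}

\begin{proof}
Write $m_\alpha=m_{S_\alpha}$; all sums of multiplicities below are over $R\times X$. For $\alpha\ne\beta$ we have $\sum m_\alpha m_\beta\le S_\alpha\cdot S_\beta$. The geometric genus of $S_\alpha$ is positive, so \eqref{adj} and \eqref{genus} give
$$
\sum m_\alpha(m_\alpha-1)\le2p_a(S_\alpha)-2\le S_\alpha^2+|G|\bigl(d_1(S_\alpha)+d_2(S_\alpha)\bigr).
$$
Also $\sum m_\alpha\le|R|\,d_1(S_\alpha)\le3|G|\,d_1(S_\alpha)$. We add up these inequalities with weights $w_\alpha w_\beta$ and use $S^2\le2d_1(S)d_2(S)$.
\end{proof}

\subsection{$G$-curves as compact open subgroups}\label{dictionary}

Let $\Omega$ be a separable closure of a function field in one variable over $k$. We give $\Aut(\Omega/k)$ the topology of pointwise convergence. It is a totally disconnected, locally compact group. Its compact open subgroups are the groups $\Gal(\Omega/F)$, where $F$ is a function field over $k$ with $\Omega/F$ separable algebraic. Put
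$$
\sG=\Aut(\Omega/k)\times G.
$$
If $Y$ is a $G$-curve, with $G$ acting on the right, then $\sG$ acts on $Y(\Omega)$ by $(u,\gamma)y=u(y)\gamma^{-1}$.

We call a compact open subgroup $W\subset\sG$ \emph{admissible} if $W\cap G=\{1\}$ and $W$ projects onto $G$. In other words, $W$ is the graph of a continuous surjection $\Gal(\Omega/F)\to G$. The fixed field of the kernel is the function field of a $G$-curve $X_W$. The tautological point $x_W\in X_W(\Omega)$ has stabiliser $W$ in $\sG$.

Suppose that $W_1$, $W_2$ and $W_1\cap W_2$ are admissible. By Galois theory the function field of $X_{W_1\cap W_2}$ is the compositum of those of $X_{W_1}$ and $X_{W_2}$. Hence the Zariski closure over $k$ of $(x_{W_1},x_{W_2})$ is an irreducible, $G$-stable correspondence with normalisation $X_{W_1\cap W_2}$. Its degree over $X_{W_i}$ is $[W_i:W_1\cap W_2]$. Its $\Omega$-points are stable under $\sG$, and its fibres above $x_{W_1}$ and $x_{W_2}$ are the orbits $W_1x_{W_2}$ and $W_2x_{W_1}$.

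\section{Sequences of congruences}\label{sequence}

Both theorems will follow from the next statement.

\begin{prop}\label{main}
For fixed $q$ there is no sequence of quadruples $(K,E_1,E_2,\ell)$ such that:
\begin{enumerate}
\item $K$ is a function field of genus $g$ over $\FF_q$, and $\ell/(g+1)\to+\infty$;
\item $E_1,E_2$ are non-isotrivial elliptic curves over $K$ which are not isogenous over $\overline K$;
\item the projective representations of $\Gal(K^s/kK)$ on $E_1[\ell]$ and $E_2[\ell]$ are conjugate in $\PGL_2(\FF_\ell)$.
\end{enumerate}
\end{prop}

Until the end of Section \ref{limit} we suppose that such a sequence is given. We omit its index and discard finitely many terms whenever convenient. The constants implied by $\ll$, $\asymp$ and $O$ do not depend on the term of the sequence.

\subsection{The correspondence attached to a congruence}

Let $\Omega=K^s$ and let $t_i$ be the separable invariant of $E_i$. Let
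$$
r_i:\Gal(\Omega/\FF_q(t_i))\to\PGL_2(\FF_\ell)
$$
be the projective representation on $\sE_{t_i}[\ell]$. We choose bases so that $r_1=r_2$ on $\Gal(\Omega/kK)$. Let $V_i\subset\sG$ be the graph of the restriction of $r_i$ to $\Gal(\Omega/k(t_i))$, and put $V_0=V_1\cap V_2$. These three groups are admissible by Lemma \ref{single}.

We write $X_i=X_{V_i}$ and $x_i=x_{V_i}$ for $i=1,2$, and $Z=X_{V_0}$. Each $X_i$ is isomorphic to $X$, with the action possibly twisted by an automorphism of $G$, so Lemmas \ref{fix} and \ref{hodge} apply to it. We denote its ramification set by $R_i$. By \ref{dictionary}, $Z$ is the normalisation of a $G$-stable correspondence $\Gamma\subset X_1\times X_2$ of degrees $d_i=[V_i:V_0]$. We put $d=\max(d_1,d_2)$. The function field of $Z/G$ is contained in $kK$, so $Z/G$ has genus at most $g$.

\subsection{A lower bound for the degree}

Hypothesis (2) and the finiteness of the constant field enter through the next lemma. We use the isogeny theorem over global function fields, due to Zarhin and Mori (see \cite[Chapter XII]{MB}): for a prime $\lambda\ne p$, the rational $\lambda$-adic Tate module of an abelian variety is semisimple and determines its isogeny class.

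\begin{lem}\label{lower}
We have $d\gg\ell$.
\end{lem}

\begin{proof}
The image of $U=\Gal(\Omega/k(t_1,t_2))$ under $(r_1,r_2)$ contains the diagonal of $G\times G$, which is a maximal subgroup. If the image is $G\times G$, then $V_0$ projects to a subgroup of index $|G|$ in $U$ and $d\ge|G|$. We may therefore suppose that $r_1=r_2$ on $U$. Then $d_i$ is the degree of $t_i$ on the curve $C$ with function field $\FF_q(t_1,t_2)$. The genus of $C$ is at most $g$.

The group $U$ is normal in $\Gal(\Omega/\FF_q(C))$. Hence for $s$ in the latter group the element $r_1(s)^{-1}r_2(s)$ centralises $G$, and so it is trivial. Let $C^\circ\subset C$ be the open set where neither $t_1$ nor $t_2$ lies in $\{0,1728,\infty\}$. Let $Q$ be the largest power of $q$ with $16Q<\ell^2$. For $x\in C^\circ(\FF_Q)$ let $a_i(x)$ be the trace of Frobenius on the fibre of $\sE_{t_i}$ at $x$. The function $\operatorname{tr}^2/\det$ is defined on $\PGL_2$, so $a_1(x)\equiv\pm a_2(x)\pmod\ell$. Since $|a_i(x)|\le2\sqrt Q<\ell/2$ we obtain
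\begin{equation}\label{equal}
a_1(x)^2=a_2(x)^2\qquad\text{for all }x\in C^\circ(\FF_Q).
\end{equation}

Fix a prime $\lambda\ne p$. Let $\sF$ be the sheaf $\operatorname{Sym}^2H^1(\sE,\QQ_\lambda)(1)$ on the $j$-line minus $\{0,1728,\infty\}$, and let $\sF_i=t_i^*\sF$ on $C^\circ$. These sheaves are lisse of rank $3$, self-dual and pure of weight $0$, with trivial determinant. The trace function of $\sF_i$ is $\tau_i=a_i^2/Q-1$. Each $\sF_i$ is geometrically absolutely irreducible, because the geometric monodromy of $\sE_{t_i}$ is open in $\SL_2(\ZZ_\lambda)$ by Igusa's theorem.

Suppose that $\sF_1$ and $\sF_2$ are geometrically isomorphic. Frobenius acts on the line of geometric homomorphisms by a scalar, whose cube is $1$ by taking determinants. So they are isomorphic over a finite extension of $K$. The characters of the two Tate modules then have equal squares on an open subgroup of the Galois group, and thus are equal on a smaller one. By the isogeny theorem this contradicts hypothesis (2).

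It follows that $H^2_c(C^\circ_k,\sF_1\otimes\sF_i)$ is $\QQ_\lambda(-1)$ for $i=1$ and vanishes for $i=2$. There are at most $6d$ geometric points outside $C^\circ$. Under a separable map with ramification index $e$, the largest slope of a sheaf is multiplied by at most $e$, since the Herbrand function satisfies $\psi(u)\le eu$. So the sum of the Swan conductors of $\sF_1\otimes\sF_i$ is $O(d)$. The Grothendieck--Ogg--Shafarevich formula \cite[Chapter 2]{Katz} gives $\dim H^1_c=O(d+g)$. By Deligne's theorem \cite{Deligne} the eigenvalues of the Frobenius of $\FF_Q$ on $H^1_c$ have modulus at most $\sqrt Q$. Hence
$$
\sum_{C^\circ(\FF_Q)}\tau_1^2=Q+O\bigl((d+g)\sqrt Q\bigr),\qquad
\sum_{C^\circ(\FF_Q)}\tau_1\tau_2=O\bigl((d+g)\sqrt Q\bigr).
$$
The two sums are equal by \eqref{equal}. Thus $d+g\gg\sqrt Q\ge\ell/(4\sqrt q)$, and we conclude because $g=o(\ell)$.
\end{proof}

\section{The thin part and closed paths}\label{thin}

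\subsection{Incidence with the thin part}

For non-empty sets $F_i\subset R_i$ we denote by $M(F_1,F_2)$ the matrix $(m_\Gamma(x,y))_{x\in F_1,\,y\in F_2}$, and by $\|M(F_1,F_2)\|$ its operator norm for the Euclidean norms.

\begin{lem}\label{blocks}
There is a family of $\gg\ell^2$ pairs $(F_1,F_2)$ such that $\|M(F_1,F_2)\|\gg d$ for each of them, and such that a point of $X_1$ lies in $F_1$ for at most $12$ members of the family.
\end{lem}

\begin{proof}
The maps $Z\to X_i$ are separable, so $2g_Z-2\ge d|G|/7$ by \eqref{genus}. Lemma \ref{lower} gives $g=o(d)$. The Riemann--Hurwitz formula for $Z\to Z/G$ therefore yields
\begin{equation}\label{ramif}
\sum_{z\in Z}\ \sum_{\sigma\in G_z-\{1\}}i_z(\sigma)\ge|G|\left(\frac d7-2g\right)\ge\frac{d|G|}8 .
\end{equation}
Let $z$ lie above $(x,y)$, with $G_z\ne\{1\}$. Since $G_z\subset G_x\cap G_y$, either $|G_z|=\ell$ and both $x,y$ are cusps, or $|G_z|\le12$ and neither is a cusp. We call $z$ parabolic in the first case and elliptic in the second. One of the two kinds contributes at least $d|G|/16$ to \eqref{ramif}.

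\smallskip
\emph{Parabolic case.} Each parabolic point contributes $\ell-1$, and $G$ is transitive on the $|G|/\ell$ cusps of $X_1$. So there are at least $d/16$ parabolic points above each cusp $x$ of $X_1$. For $i=1,2$ the sum of $e_i(z)$ over all parabolic points is at most $d|G|/\ell$. By transitivity, the sum of $e_1(z)+e_2(z)$ over those above $x$ is at most $2d$. Hence at least half of these satisfy $e_1(z)+e_2(z)\le64$, and $\gg d$ of them have the same type $(e_1,e_2)$.

Let $z$ be a point of this type and let $y$ be its image in $X_2$. Then $G_y=G_z=G_x$, and the characters on the cotangent lines satisfy $\chi_x=\chi_z^{e_1}$ and $\chi_y=\chi_z^{e_2}$. As $\chi_x$ is non-trivial, $e_1$ is prime to $\ell$, so $\chi_y$ is determined by $x$ and $(e_1,e_2)$. By Lemma \ref{fix}(2) all these points $z$ have the same image $y$. Thus $m_\Gamma(x,y)\gg d$. We take the $|G|/\ell$ pairs $(\{x\},\{y\})$ obtained in this way.

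\smallskip
\emph{Elliptic case.} Applying $\sigma-1$ to the pull-back of a uniformiser of $X_i$, we get $i_z(\sigma)\le36e_i(z)$ from Lemma \ref{fix}(1). So $i_z(\sigma)\le36m(z)$. Let $F_i(\sigma)$ be the fixed set of $\sigma$ in $X_i$. Summing over the non-trivial elements of order at most $12$, we have
$$
\sum_\sigma\ \sum_{F_1(\sigma)\times F_2(\sigma)}m_\Gamma\gg d|G|,\qquad
\sum_\sigma\bigl(|F_1(\sigma)|+|F_2(\sigma)|\bigr)\le6|G| .
$$
There is therefore a $\sigma$, with non-empty fixed sets, such that
$$
\sum_{F_1(\sigma)\times F_2(\sigma)}m_\Gamma\gg d\sqrt{|F_1(\sigma)|\,|F_2(\sigma)|}.
$$
Testing on constant vectors gives $\|M(F_1(\sigma),F_2(\sigma))\|\gg d$. The same holds for each conjugate of $\sigma$, and there are at least $|G|/(\ell+1)$ of them. A point of $X_1$ is fixed by at most $12$ of these conjugates.
\end{proof}

\subsection{Closed paths in the generic orbit}

Consider the bipartite graph with vertex set $X_1(\Omega)\sqcup X_2(\Omega)$ and edge set $\Gamma(\Omega)$. For $x'\in X_1(\Omega)$ let $\nu(x')$ be the number of paths of length two from $x_1$ to $x'$. Then $\sum_{x'}\nu(x')^2$ is the number of closed paths of length four based at $x_1$.

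\begin{prop}\label{cycles}
We have $d_1\asymp d_2\asymp\ell$ and $\sum_{x'}\nu(x')^2\gg\ell^3$.
\end{prop}

\begin{proof}
Let $M$ be one of the matrices given by Lemma \ref{blocks}. Its row sums are at most $d_1$ and its column sums at most $d_2$. So $d\ll\|M\|\le\sqrt{d_1d_2}$, and $d_1\asymp d_2$.

The sum of the squares of the entries of a matrix is at least the square of its norm. Lemma \ref{blocks} and Lemma \ref{hodge}, applied to $\Gamma$, thus give
$$
\ell^2d^2\ll d^2+\ell^3d .
$$
Since $\ell\to+\infty$ this means that $d\ll\ell$. With Lemma \ref{lower} we get $d\asymp\ell$.

Now let $S=\Gamma^t\Gamma=\sum_\alpha w_\alpha S_\alpha$. By Lemma \ref{compose}, the restriction of $m_S$ to $F_1\times F_1$ dominates $MM^t$ entry by entry, and $\|MM^t\|=\|M\|^2\gg d^2$. The fibres of the $S_\alpha$ above the generic point $x_1$ are reduced and disjoint, and $\nu=w_\alpha$ on that of $S_\alpha$. As $S$ is symmetric,
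$$
\sum_\alpha w_\alpha^2d_2(S_\alpha)=\sum_\alpha w_\alpha^2d_1(S_\alpha)=\sum_{x'}\nu(x')^2 .
$$
Lemma \ref{hodge}, applied to $S$, now gives
$$
\ell^2d^4\ll d^4+\ell^3\sum_{x'}\nu(x')^2 .
$$
Hence $\sum_{x'}\nu(x')^2\gg d^4/\ell\gg\ell^3$.
\end{proof}

\section{The compactness argument}\label{limit}

\subsection{Approximate groups}

Let $\kappa\ge1$. A $\kappa$-approximate group in a locally compact group is an open, relatively compact, symmetric set $A$ containing the identity such that $A^2$ is covered by $\kappa$ left translates of $A$. We write $|\cdot|$ for Haar measure. We need three results, in each of which $\kappa'$ depends only on $\kappa$.

\begin{itemize}
\item[(T)] (Tao \cite[Theorem 5.4]{Tao}.) Let $B$ be a non-empty, open, relatively compact subset of a unimodular group, with $\|1_B*1_{B^{-1}}\|_2^2\ge|B|^3/\kappa$. Then there are a $\kappa'$-approximate group $A$ and an element $x$ such that $|A|\le\kappa'|B|$ and $|B\cap xA|\ge|B|/\kappa'$.

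\item[(C)] (Carolino \cite[Theorem 1.9]{Carolino}; see also \cite{TT}.) Let $A$ be a $\kappa$-approximate group. There are a subgroup $L$ and a compact normal subgroup $H$ of $L$ such that $H\subset A^4$, the quotient $L/H$ is a Lie group, and $A$ is covered by $\kappa'$ left cosets of $L$.

\item[(BGT)] (Breuillard--Green--Tao \cite[Theorem 1.6]{BGT}.) Let $A$ be a $\kappa$-approximate group in a discrete group. There are a subgroup $L$ and a finite normal subgroup $H$ of $L$ such that $H\subset A^4$, the quotient $L/H$ is nilpotent, and $A$ is covered by $\kappa'$ left cosets of $L$.
\end{itemize}

We combine the last two as Tessera and Tointon do in \cite{TT}.

\begin{lem}\label{nilp}
Let $A$ be a $\kappa$-approximate group in a totally disconnected, locally compact group. There are a subgroup $L$ and a compact open subgroup $H\subset A^{12}$, normal in $L$, such that $L/H$ is nilpotent and $A$ is covered by $O_\kappa(1)$ left cosets of $L$.
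\end{lem}

\begin{proof}
Let $L_0,H_0$ be given by (C). The group $L_0$ is locally compact, hence closed. It is open, because finitely many of its cosets cover $A$. The Lie group $L_0/H_0$ is totally disconnected, hence discrete, so $H_0$ is open.

The intersection of a left translate of $A$ with a left coset of $L_0$ is contained in a left translate of $A_0=A^2\cap L_0$. It follows that $A_0$ is a $\kappa^3$-approximate group in $L_0$, and that $O_\kappa(1)$ translates of $A_0$ cover $A$. We apply (BGT) to the image of $A_0$ in $L_0/H_0$, and let $L,H$ be the preimages of the resulting groups. Then $H\subset A_0^4H_0\subset A^{12}$.
\end{proof}

\subsection{Construction of a large compact subgroup}

\begin{prop}\label{core}
There is an admissible subgroup $W\subset\sG$ such that $[V_1:V_1\cap W]$ is bounded and $[W:V_1\cap W]\to+\infty$.
\end{prop}

\begin{proof}
We work in the open subgroup of $\sG$ generated by $V_1$ and $V_2$. It is unimodular, being generated by compact subgroups. We normalise its Haar measure by $|V_1|=1$. Let $B=V_1V_2$, so that $|B|=d_2$.

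Let $u_1\in V_1$ and $u_2\in V_2$ be independent and uniformly distributed. Then $u_1u_2$ is uniformly distributed in $B$, and by \ref{dictionary} the law of $u_1u_2x_1$ is $\nu/(d_1d_2)$. The function $|B|^{-2}\,1_B*1_{B^{-1}}$ is the density of $u_1u_2u_1'$, where $u_1'$ is an independent copy of $u_1$. Its value at an element $s$ is therefore $\nu(sx_1)/(d_1d_2)$. Proposition \ref{cycles} gives
$$
\|1_B*1_{B^{-1}}\|_2^2=\frac{d_2^2}{d_1^2}\sum_{x'}\nu(x')^2\gg|B|^3 .
$$
By (T) there are an $O(1)$-approximate group $A$ and an element $x$ such that $|A|\ll\ell$ and such that $u_1u_2\in xA$ with probability $\gg1$. Let $L,H$ be given by Lemma \ref{nilp}.

Some left coset of $L$ contains $u_1u_2$ with probability $\gg1$. We can write it as $v_1v_2L$ with $v_i\in V_i$. For fixed $u_1$, the set of $u_2$ with $u_1u_2\in v_1v_2L$ is empty or a coset of $V_2\cap L$. For fixed $u_2$, the set of such $u_1$ is empty or a coset of $V_1\cap v_1v_2L(v_1v_2)^{-1}$. So these two subgroups have bounded index in $V_2$ and $V_1$ respectively. Put $L'=v_2Lv_2^{-1}$ and $H'=v_2Hv_2^{-1}$. Then $V_i'=V_i\cap L'$ has bounded index in $V_i$ for both $i=1$ and $i=2$.

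Let $W$ be the open subgroup generated by $V_1'$ and $V_2'$. Its image in the discrete nilpotent group $L'/H'$ is generated by two finite subgroups, so it is finite. Hence $W$ is compact. Moreover
$$
|W|\ge|V_1'V_2'|\ge|V_1'|\,|V_2'|/|V_0|\gg d_2,
$$
so the two indices behave as stated.

It remains to see that $W$ is admissible. It projects onto $G$, since $V_1'$ projects onto a subgroup of bounded index. So $W\cap G$ is normal in $G$, and we have to exclude that $G\subset W$. In that case the perfect group $G$ is contained in $H'$. As it is normal in $\sG$, it is contained in $H\subset A^{12}$. Choose $u_2\in V_2$ such that $\Phi=V_1\cap xAu_2^{-1}$ has measure $\gg1$. The sets $\gamma\Phi$ for $\gamma\in G$ are pairwise disjoint, and they are contained in $xGAu_2^{-1}\subset xA^{13}u_2^{-1}$. Thus $\ell^3\ll|A^{13}|\ll|A|\ll\ell$, which is absurd.
\end{proof}

\subsection{End of the proof of Proposition \ref{main}}

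We now show that the groups given by Proposition \ref{core} cannot exist. If $W$ contained $V_1$, then $X_1\to X_W$ would have unbounded degree, and Lemma \ref{hurwitz} would be contradicted at once. In general we first modify $W$.

\subsubsection{Separating the conjugates of $W$}

Let $V'$ be the largest normal subgroup of $V_1$ contained in $W$. The group $\Sigma=V_1/V'$ has bounded order, so along a subsequence we can identify it with a fixed finite group. For $s\in\Sigma$ the conjugate $sWs^{-1}$ is well defined. We put $\delta(s)=[W:W\cap sWs^{-1}]$. Passing to a further subsequence, we may suppose that each $\delta(s)$ is bounded or tends to infinity. Since $\delta(ss')\le\delta(s)\delta(s')$, the elements for which it is bounded form a subgroup $\Sigma_0$.

Let $V''$ be the preimage of $\Sigma_0$ in $V_1$, and put
$$
W_0=\bigcap_{s\in\Sigma_0}sWs^{-1},\qquad W'=W_0V''.
$$
The group $W_0$ contains $V'$ and is normalised by $V''$. So $W'$ is a compact open subgroup, and $W_0$ has bounded index in both $W$ and $W'$. The group $W'$ projects onto $G$, because $V'$ does. Then $W'\cap G$ is a normal subgroup of $G$ of bounded order, hence trivial, and $W'$ is admissible.

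If $v\in V_1-V''$ then $[W':W'\cap vW'v^{-1}]\to+\infty$. In particular $V_1\cap W'=V''$. Replacing $W$ by $W'$, we keep the conclusion of Proposition \ref{core} and have in addition
\begin{equation}\label{apart}
[W:W\cap vWv^{-1}]\to+\infty\quad\text{uniformly for }v\in V_1-W .
\end{equation}

\subsubsection{The contradiction}

Let $Y=X_W$ and $y=x_W$, and let $h$ be the genus of $Y$. By Lemma \ref{hurwitz} we have $h\gg|G|\ge g_X$. Put
$$
a=[V_1:V_1\cap W],\qquad D=[W:V_1\cap W],
$$
so that $a$ is bounded and $D\to+\infty$. The group $V_1\cap W$ contains $V'$, so it is admissible. It defines an irreducible correspondence $\Lambda\subset Y\times X_1$, of degree $D$ over $Y$ and degree $a$ over $X_1$. By \eqref{norm}, with the factors exchanged,
\begin{equation}\label{upper}
\langle\Lambda,\Lambda\rangle\le2aD+2ag_X .
\end{equation}

The paths of length two starting at $y$ are $(y,\,wx_1,\,wvy)$, with $w\in W$ and $v\in V_1$. There are $aD$ of them. Exactly $D$ return to $y$, namely those with $v\in W$. For $v\notin W$ the group $W\cap vWv^{-1}$ contains $V'$, so it is admissible. By \ref{dictionary} the closure of $(y,wvy)$ is then an irreducible correspondence of degree $[W:W\cap vWv^{-1}]$ over the first factor. Its degree over the second factor is the same, because conjugation by an element of a compact subgroup preserves Haar measure. Hence
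$$
\Lambda^t\Lambda=D\Delta+\sum_\alpha w_\alpha S_\alpha,
$$
where $S_\alpha$ is irreducible of degree $\delta_\alpha$ over each factor and $\sum_\alpha w_\alpha\delta_\alpha=(a-1)D$. By \eqref{apart} the $\delta_\alpha$ tend to infinity uniformly.

The Cauchy--Schwarz inequality and \eqref{norm} give
$$
|\langle S_\alpha,\Delta\rangle|\le\sqrt{2h\,(2\delta_\alpha^2+2h\delta_\alpha)}=2h\delta_\alpha\sqrt{\frac1h+\frac1{\delta_\alpha}}=o(h\delta_\alpha).
$$
By \eqref{trace} we get $\langle\Lambda,\Lambda\rangle=2hD(1+o(1))$. Comparing with \eqref{upper},
$$
1+o(1)\le\frac ah+\frac{ag_X}{hD}.
$$
The right-hand side tends to $0$. This contradiction proves Proposition \ref{main}. \qed

\section{Proofs of Theorems \ref{Main1} and \ref{Main2}}\label{last}

By Proposition \ref{main} we can choose $c(q)$ such that the following holds for $\ell>c(q)(g+1)$: Lemma \ref{single} applies, and any two non-isotrivial curves over $K$ whose geometric projective representations modulo $\ell$ are conjugate are isogenous over $\overline K$.

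\subsection{Proof of Theorem \ref{Main2}}

Let $i\ne j$. The projective image of $\Gal(K^s/kK)$ on $E_i[\ell]\times E_j[\ell]$ surjects onto both factors of $G\times G$. It is not the graph of an automorphism, since $\Aut(G)=\PGL_2(\FF_\ell)$. By Goursat's lemma it is $G\times G$. As $\SL_2(\FF_\ell)^2$ is a perfect central extension of $G\times G$, the linear image is $\SL_2(\FF_\ell)^2$. Finally, a subgroup of a product of finitely many perfect groups which surjects onto every pair of factors is the whole product \cite[Lemma 5.2.2]{Ribet}. \qed

\subsection{Proof of Theorem \ref{Main1}}

Suppose that $E_1[\ell]\cong E_2[\ell]$. For an isotrivial curve the image of $\Gal(K^s/kK)$ has order at most $24$. By Lemma \ref{single}, either both curves are isotrivial or neither is.

\subsubsection{Non-isotrivial curves}

The curves are isogenous over $\overline K$. The group of homomorphisms from $E_1$ to $E_2$ over $\overline K$ is then infinite cyclic, and its elements are defined over $K^s$. Let $\phi$ be a generator; the Galois group acts on it through a character $\varepsilon$ with values in $\{\pm1\}$. As $\phi$ is not divisible by $\ell$, it is non-zero on $E_1[\ell]$. Composing with the given isomorphism, we obtain a line in $\operatorname{End}(E_1[\ell])$ on which the Galois group acts through $\varepsilon$. This line is stable under conjugation by $\SL_2(\FF_\ell)$, so it is the line of scalars. Hence $\varepsilon=1$, and $\phi$ is defined over $K$.

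\subsubsection{Isotrivial curves}

For each $j\in\FF_q$ fix an elliptic curve over $\FF_q$ with invariant $j$. Then $E_i$ is a twist of one of these curves, say $E_i^0$. The action of $\Gal(K^s/K)$ on the Tate modules of $E_1$ and $E_2$, at all primes other than $p$, factors through a single continuous homomorphism to
$$
\bigl(\Aut(E^0_{1,k})\times\Aut(E^0_{2,k})\bigr)\rtimes\Gal(k/\FF_q).
$$
Its image $\Pi$ surjects onto $\Gal(k/\FF_q)$, so it is an open subgroup of index at most $24^2$. For given $q$ there are only finitely many triples $(E_1^0,E_2^0,\Pi)$.

The elements of $\Pi$ which lie above an integral power of Frobenius are dense in $\Pi$. They act through quasi-isogenies of $E^0_{1,k}$ and $E^0_{2,k}$, so their two traces lie in $\ZZ[1/p]$ and do not depend on the prime. If the two traces agree on all these elements, then $E_1$ and $E_2$ are isogenous over $K$ by the isogeny theorem. Otherwise we fix, for this triple, one element on which they differ. The prime $\ell$ must divide the numerator of the difference, and this is excluded by enlarging $c(q)$. \qed

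\begin{thebibliography}{99}

\bibitem{BT} B. Bakker and J. Tsimerman, \emph{$p$-torsion monodromy representations of elliptic curves over geometric function fields}, Ann. of Math. \textbf{184} (2016), 709--744.

\bibitem{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\FF_p)$}, Ann. of Math. \textbf{167} (2008), 625--642.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES \textbf{116} (2012), 115--221.

\bibitem{Carolino} P. K. Carolino, \emph{The structure of locally compact approximate groups}, Ph.D. thesis, University of California, Los Angeles, 2015.

\bibitem{CH} A. C. Cojocaru and C. Hall, \emph{Uniform results for Serre's theorem for elliptic curves}, Int. Math. Res. Not. (2005), no. 50, 3065--3080.

\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

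\bibitem{Huppert} B. Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem{Igusa} J. Igusa, \emph{Fibre systems of Jacobian varieties III}, Amer. J. Math. \textbf{81} (1959), 453--476.

\bibitem{KS} E. Kani and W. Schanz, \emph{Modular diagonal quotient surfaces}, Math. Z. \textbf{227} (1998), 337--366.

\bibitem{Katz} N. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies 116, Princeton, 1988.

\bibitem{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, Princeton, 1985.

\bibitem{Mazur} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978), 129--162.

\bibitem{MB} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque \textbf{129} (1985).

\bibitem{Poonen} B. Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. \textbf{14} (2007), 691--701.

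\bibitem{Raimbault} J. Raimbault, \emph{On the convergence of arithmetic orbifolds}, Ann. Inst. Fourier \textbf{67} (2017); arXiv:1311.5375.

\bibitem{Ribet} K. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. \textbf{98} (1976), 751--804.

\bibitem{Sajadi} F. Sajadi, \emph{Frey--Mazur theorem for semistable elliptic curves over function fields}, arXiv:2610.21529.

\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem{Serre_local} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\bibitem{Serre_Cheb} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\bibitem{Tao} T. Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica \textbf{28} (2008), 547--594.

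\bibitem{TT} R. Tessera and M. Tointon, \emph{A finitary structure theorem for vertex-transitive graphs of polynomial growth}, Combinatorica \textbf{41} (2021), 263--298.

\end{thebibliography}

\end{document}
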